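\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\QQ}{\mathsf Q}
\newcommand{\HH}{\mathsf H}
\newcommand{\Str}{\mathsf S}
\newcommand{\Gh}{\mathsf G}
\newcommand{\EE}{\mathsf E}
\newcommand{\UU}{\mathsf U}
\newcommand{\DD}{\mathsf D}
\newcommand{\rr}{\mathsf r}
\newcommand{\bb}{\mathsf b}
\newcommand{\Spin}{\mathsf{3Spin}}
\newcommand{\Coh}{\mathsf{CohRel}}
\newcommand{\Chow}{\mathsf{ChowRel}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\st}{\mathrm{st}}
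\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{All tautological relations on $\Mbar_{2,n}$ in cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Canning, Kong, Pandharipande, Petersen, Pixton, and Schmitt attach a tautological class $\QQ_P$ on $\Mbar_{2,14+2m}$ to every homogeneous symmetric polynomial $P$ of degree $m$ in three variables. They show that $\QQ_1$ is a cohomological relation which is not a $3$-spin relation. We determine exactly which $\QQ_P$ vanish in cohomology. For nonzero translation invariant $P$, the condition is that $m$ be even. These new relations, together with the $3$-spin relations, generate all cohomological tautological relations on $\Mbar_{2,n}$ for every $n$.

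The results are unconditional because we also prove that a cuspidal Hecke eigenform of level one and weight divisible by $4$ never has vanishing central $L$-value. The proof uses modular symbols and the $3$-adic representation theory of $\PGL_2(\Q_3)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Tautological relations}
The strata algebra $\Str^*_{g,n}$ surjects onto the tautological rings of $\Mbar_{g,n}$ in Chow and in cohomology.\footnote{We work over $\mathbb C$, and all (co)homology and Chow groups have rational coefficients.} As in \cite{Q}, we call the kernels $\Chow^*_{g,n}$ and $\Coh^*_{g,n}$. Pixton's ideal of $3$-spin relations \cite{Pixton} satisfies
\[
\Spin^*_{g,n}\subset\Chow^*_{g,n}\subset\Coh^*_{g,n}
\]
by \cite{Janda,PPZ}. For $g\le1$, the three ideals agree by theorems of Keel \cite{Keel} and Petersen \cite{P1}, so the tautological rings have explicit presentations.

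In genus $2$, the $3$-spin relations are not enough. The main theorem of \cite{Q} gives an element of $\Coh^9_{2,14}$ outside $\Spin^9_{2,14}$.\footnote{In Chow, an extra relation in genus $10^{60}$ has been proposed in \cite{OpenAI}, and one in genus $4$, conditional on the Bloch--Beilinson conjecture, in \cite{QQ}.} Our goal is to write down all the missing cohomological relations in genus $2$.

\subsection{The relations \texorpdfstring{$\QQ_P$}{QP}}
We recall the classes of \cite[Definition 2.4]{Q}. Let $a,b,c\ge1$ have sum $k+2$. The graph $\Theta_{abc}$ consists of vertices $v,w$ joined by three paths with $a$, $b$, and $c$ edges. All vertices have genus $0$. Call the markings $1,\dots,k$ red and the markings $k+1,\dots,2k$ blue, and put one pair $(i,k+i)$ on each vertex other than $v$. The signed average over the permutations of the red markings and of the blue markings is a class $[\Theta_{abc}]\in\Str^{k+2}_{2,2k}$.

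Let $\mathcal S_m\subset\Q[x,y,z]$ be the space of homogeneous symmetric polynomials of degree $m$. For $P\in\mathcal S_m$, define
\[
\QQ_P=\sum f_{abc}[\Theta_{abc}]\in\Str^{9+m}_{2,14+2m}\,,\qquad
\sum f_{abc}\,x^ay^bz^c=xyz(x-y)^2(x-z)^2(y-z)^2P\,.
\]
The relation on $\Mbar_{2,14}$ is $\QQ_1$. It is proven in \cite{Q} that $\QQ_P$ vanishes in cohomology for $m\le2$, and the behavior for general $P$ is posed there as a question. The answer involves the operators
\[
\DD=\partial_x+\partial_y+\partial_z\,,\qquad
\UU=x^2\partial_x+y^2\partial_y+z^2\partial_z+6(x+y+z)\,.
\]
The kernel $\T_m\subset\mathcal S_m$ of $\DD$ consists of the translation invariant polynomials. We have $\bigoplus_m\T_m=\Q[p_2,p_3]$, where
\[
p_2=(x-y)^2+(y-z)^2+(z-x)^2\,,\qquad p_3=(2x-y-z)(2y-z-x)(2z-x-y)\,.
\]
Every $P\in\mathcal S_m$ has a unique expansion $P=\sum_{d\le m}\UU^{m-d}P_d$ with $P_d\in\T_d$.

\begin{thm}\label{which}
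We have $\QQ_P\in\Coh^{9+m}_{2,14+2m}$ if and only if $P_d=0$ for all odd $d$.
\end{thm}

\begin{thm}\label{notspin}
We have $\QQ_P\notin\Spin^{9+m}_{2,14+2m}$ for all $P\ne0$.
\end{thm}

Every $\QQ_P$ pairs to zero with all tautological classes \cite[Theorem 2.5]{Q}. By Theorem \ref{which}, $\QQ_{p_3}$ is nevertheless nonzero in cohomology. It is thus an explicit witness to the failure of Poincar\'e duality in the tautological cohomology of $\Mbar_{2,20}$, which was proven in \cite{P3,PT} by comparing Betti numbers.

\subsection{Completeness}
A \emph{tautological operator} $\Str^*_{2,n'}\to\Str^*_{2,n}$ is a linear combination of composites of permutations of markings, forgetful pullbacks and pushforwards, and multiplications by elements of the strata algebra. Such operators preserve $\Coh$ and $\Chow$, and by \cite[Proposition 1]{Pixton} also $\Spin$.

Let $C[n]$ be the Fulton--MacPherson space \cite{FM} of a nonsingular genus $2$ curve $C$. Let $V_\lambda$ be the irreducible representation of $\Sp_4$ with highest weight $\lambda$.

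\begin{thm}\label{complete}
For every $n$, the ideal $\Coh^*_{2,n}$ is spanned by $\Spin^*_{2,n}$ and the images under tautological operators of the relations
\[
\QQ_{p_2^{i}p_3^{2j}}\in\Coh^{9+2i+6j}_{2,\,14+4i+12j}\,,\qquad i,j\ge0\,.
\]
None of these generators follows from the others. As representations of $\Sigma_n$,
\[
\Coh^r_{2,n}/\Spin^r_{2,n}\;\cong\bigoplus_{m\ \mathrm{even}}\T_m\otimes\Hom_{\Sp_4}\big(V_{m+7,m+7}\,,\HH^{2r-4}(C[n])\big)\,.
\]
\end{thm}

In particular, the $3$-spin relations are complete for $n\le13$, and the permutations of $\QQ_1$ are all that is missing for $n=14$. The number of new generators with $n$ markings is zero unless $n\equiv2\pmod4$, and then it is the dimension of the space of level one cusp forms of weight $n+4$.

\subsection{Central values}
The cohomology of $\M_{2,n}^\ct$ depends on which level one eigenforms $f$ have vanishing central value $L(f,\frac12)$. In weight $2$ mod $4$, the functional equation forces vanishing. In weight $0$ mod $4$, non-vanishing has been a conjecture, see \cite[Remark 4.6]{Q} and \cite[Section 2]{P2}. It follows from Maeda's conjecture \cite{CF}, and hence holds up to weight $14000$ \cite{GM}. In large weight, it is known for a positive proportion of eigenforms \cite{Luo}. We need the full statement for Theorems \ref{which}--\ref{complete}.

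\begin{thm}\label{central}
Let $f$ be a cuspidal Hecke eigenform for $\mathrm{SL}_2(\Z)$ of weight divisible by $4$. Then $L(f,\frac12)\ne0$.
\end{thm}

\subsection{Path of the proofs of Theorems \ref{which}--\ref{complete}}
In Section \ref{sec:sl2}, we realize $\DD$ and $\UU$ by tautological operators, which reduces Theorem \ref{which} to translation invariant $P$. In Section \ref{sec:ghost}, we treat these $P$ using Petersen's results on local systems \cite{P2,P3}. We also show that the resulting relations generate all the $\Delta_0$-ghosts of \cite{Q}. In Section \ref{sec:spin}, we identify the space of ghosts with $\Coh/\Spin$, which answers \cite[Question 4.18]{Q}. Our results do not decide whether the new relations hold in Chow, see Section \ref{sec:chow}.

\subsection{Path of the proof of Theorem \ref{central}}
The modular symbol of $f$ along the path from $0$ to $\infty$ is a functional $z$ on a Banach representation of $\PGL_2(\Q_3)$. This point of view is due to Breuil and Emerton, see \cite{Emerton} and the later work \cite{CW}. By Manin's continued fraction argument, $z$ generates an invariant lattice over the Iwasawa algebra of $\PGL_2(\Z_3)$. If the central value vanishes with even sign, then $z$ is divisible, after inverting $3$, by an element of the radical of this algebra. We obtain a contradiction from the structure of the representation modulo $3$. The argument is given in Section \ref{sec:central} and is independent of the rest of the paper.

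\section{Raising and lowering}\label{sec:sl2}

Throughout, $P\in\mathcal S_m$ and $k=m+7$. Let $\pi_i$ forget the marking $i$, let $D_S$ be the divisor of rational tails with marking set $S$, and let
\[
\partial_{ij}(\alpha)=\pi_{i*}\pi_{j*}(D_{ij}\cdot\alpha)\,.
\]

\begin{lem}\label{lower}
In the strata algebra, $\pi_{i*}\QQ_P=0$ for all $i$, and $D_S\cdot\QQ_P=0$ unless $S$ consists of one red and one blue marking. If $i$ is red and $j$ is blue, then $\partial_{ij}\QQ_P=\pm k^{-2}\QQ_{\DD P}$.
\end{lem}

\begin{proof}
The graphs are undecorated and have no separating edge. Each leg lies on a vertex of valence at least $4$, which carries exactly one leg of each color. The first two claims follow.

A fraction $k^{-2}$ of the labelings put $i$ and $j$ on a given vertex $u\neq v$. On these, $\partial_{ij}$ gives zero if $u=w$, and removes $u$ from its path otherwise. Hence
\[
\partial_{ij}[\Theta_{abc}]=\pm k^{-2}\big((a-1)[\Theta_{a-1,b,c}]+(b-1)[\Theta_{a,b-1,c}]+(c-1)[\Theta_{a,b,c-1}]\big)\,.
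\]
This is the action of $\DD$ on $x^{a-1}y^{b-1}z^{c-1}$, and $\DD$ kills $(x-y)(x-z)(y-z)$.
\end{proof}

\begin{prop}\label{raise}
For each $m$, there is a tautological operator which sends $\QQ_P$ to $\QQ_{\UU P}$ modulo $\Spin$ for all $P\in\mathcal S_m$.
\end{prop}

\begin{proof}
Let $\Gamma$ be a labeling of $\Theta_{abc}$ by pairs, and let $(\rr,\bb)$ be a new red and blue pair. We write $\equiv$ for equality modulo $\Spin$ after antisymmetrizing in each color. A graph with two legs of one color on a vertex is $\equiv0$. So, by WDVV, the following rule holds at a vertex with red legs $\rr,\rr'$ and two other half-edges $p,q$:
\begin{equation}\label{rule}
\text{the sum of the splittings which separate $\{\rr,p\}$ from $\{\rr',q\}$ is $\equiv0$.}
\end{equation}
Let $E(u)$ be the set of edges at $u$. We write $(A)_u$ for the graph obtained by placing the new legs on $u$ and then splitting $u$ with the half-edges $A$ on one side. For $u\ne v$, the old legs of $u$ are called $\rr',\bb'$.

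\vspace{5pt}
\noindent\emph{Adding one leg.} We first add only $\rr$. By WDVV, $\Gamma^\rr=(\rr e)_v$ is independent of $e\in E(v)$. If $E(u)=\{e,e'\}$, then \eqref{rule} gives $(\rr e)_u\equiv-(\rr'e')_u\equiv(\rr e')_u$. Sliding along the paths, we find $(\rr e)_u\equiv\Gamma^\rr$ for all $u$ and $e$. We claim
\begin{equation}\label{oneleg}
\Big(2\psi_\rr-\sum_{\bb'\ \mathrm{blue}}D_{\rr\bb'}\Big)\cdot\pi_\rr^*\Gamma\equiv(k+4)\,\Gamma^\rr\,.
\end{equation}
Placing $\rr$ on $v$ contributes $2\Gamma^\rr$. For $u\ne v$, let $d=|E(u)|$, and let $\sigma_j$ be the sum of the $(\rr A)_u$ over $A\subset E(u)$ with $|A|=j$. On $u$, we have
\[
\psi_\rr\equiv\sigma_1+\dots+\sigma_d\,,\qquad D_{\rr\bb'}\equiv-\sigma_d\,,\qquad \sigma_1+2\sigma_2+\dots+d\sigma_d\equiv0\,,
\]
where the last relation is \eqref{rule} for $(p,q)=(e,\bb')$, summed over $e$. The contribution of $u$ is therefore $\frac12\sigma_1\equiv\Gamma^\rr$ if $d=2$, and $\sigma_1\equiv3\Gamma^\rr$ if $d=3$. There are $k-1$ vertices with $d=2$, so \eqref{oneleg} holds. The same is true for $\Gamma^\bb$ with the colors exchanged.

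\vspace{5pt}
\noindent\emph{Adding two legs.} We have $D_{\rr\bb}\cdot\pi_\rr^*\pi_\bb^*\Gamma=\sum_u(\rr\bb)_u$. Let $\Gamma_e$ be the theta graph in which the path through $e$ has been lengthened by one vertex carrying $\rr,\bb$. For $u\ne v$, rule \eqref{rule} gives $\sum_{A\subset E(u)}(\rr\bb A)_u\equiv0$. Exchanging the two pairs shows that complementary subsets $A$ contribute equally. Hence
\[
(\rr\bb)_u\equiv-\Gamma_e\ \ \text{if }E(u)=\{e,e'\}\,,\qquad(\rr\bb)_w\equiv-\sum_{e\in E(w)}\Gamma_e\,.
\]
Let $E(v)=\{e_1,e_2,e_3\}$. By WDVV, $(\rr\bb)_v+\Gamma_{e_3}\equiv(\rr e_1)_v+(\bb e_2)_v$. Moreover,
\[
\pi_\bb^*\Gamma^\rr\equiv(\rr e_1)_v+\Gamma_{e_1}\,,\qquad\pi_\rr^*\Gamma^\bb\equiv(\bb e_2)_v+\Gamma_{e_2}\,.
\]
Summing over all vertices, we obtain
\[
\pi_\bb^*\Gamma^\rr+\pi_\rr^*\Gamma^\bb-D_{\rr\bb}\cdot\pi_\rr^*\pi_\bb^*\Gamma
\equiv(a+1)[\Theta_{a+1,b,c}]+(b+1)[\Theta_{a,b+1,c}]+(c+1)[\Theta_{a,b,c+1}]\,.
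\]
By \eqref{oneleg}, the antisymmetrized left side is the image of $[\Theta_{abc}]$ under a tautological operator depending only on $k$. The right side is the action of $\sum(x^2\partial_x+x)$ on $x^ay^bz^c$. Since $\sum x^2\partial_x$ multiplies $xyz(x-y)^2(x-z)^2(y-z)^2$ by $5(x+y+z)$, the induced operator on $P$ is $\UU$.
\end{proof}

On $\mathcal S_m$, we have $[\DD,\UU]=2m+18$. Thus $\DD\UU^j=j(2d+17+j)\,\UU^{j-1}$ on $\T_d$. These scalars are nonzero for $j\geq 1$. The existence and uniqueness of the expansion $P=\sum\UU^{m-d}P_d$ follow, and each $P_d$ is obtained from $P$ by a noncommutative polynomial in $\DD$ and $\UU$.

\begin{cor}\label{primary}
The class $\QQ_P$ lies in $\Coh$ if and only if all $\QQ_{P_d}$ do.
\end{cor}

\section{Ghosts and local systems}\label{sec:ghost}

\subsection{The fibers}
The fibers of $\M^\rt_{2,n}\to\M_2$ are the spaces $C[n]$. Let $\mathcal R^q$ be the local system with fiber $\HH^q(C[n])$. It is a sum of Tate twists of the local systems $\V_\lambda$ with $|\lambda|\equiv q\pmod2$. The Leray spectral sequences of $\M_{2,n}^\rt\to\M_2$ and $\M_{2,n}^\ct\to\M_2^\ct=\A_2$ degenerate \cite[Theorem 2.1]{P3}. Tautological operators are defined relative to the base. They therefore preserve the Leray filtrations, and act on the graded pieces through their action on the fibers.

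\begin{lem}\label{fiber}
\begin{enumerate}[\upshape(i)]
\item Every $\Sp_4$-equivariant linear map $\HH^*(C[n'])\to\HH^*(C[n])$ is induced by a tautological operator.
\item Consider the operators $\pi_{i*}$, $\partial_{ij}$, and multiplication by $D_S$ for $|S|\ge3$. Their common kernel in $\HH^n(C[n])$ contains only representations $V_\lambda$ with $|\lambda|=n$. The same holds for the quotient of $\HH^n(C[n])$ by the images of their adjoints.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $\HH^*(C[n])$ is generated over $\HH^*(C^n)$ by the $D_S$ with $|S|\ge3$ \cite{FM}. By the first fundamental theorem of invariant theory, all its $\Sp_4$-invariants are therefore tautological. A map as in (i) is given by an invariant class on $C[n']\times C[n]$. Pulling this class back along the birational morphism from $C[n'+n]$ proves (i).

The two claims in (ii) are Poincar\'e dual, and we prove the second. The quotient is spanned by $\HH^n(C^n)$. Every K\"unneth component other than $\HH^1(C)^{\otimes n}$ has a factor $\HH^0(C)$, so it lies in the image of some $\pi_i^*$. Modulo the classes already discarded, the adjoint of $\partial_{ij}$ inserts the symplectic form in the slots $i,j$. What remains is a quotient of the traceless tensors.
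\end{proof}

We will use the following known facts.
\begin{enumerate}[(L1)]
\item $\HH^p(\M_2,\V_\lambda)=0$ if $p>3$ or $|\lambda|$ is odd, by affineness and the hyperelliptic involution.
\item $\HH^1(\M_2,\V_\lambda)=0$ unless $\lambda=(2,2)$, in which case the group is $\Q(-3)$. See \cite[Section 6]{Watanabe}, which is based on \cite{P3}.
\item $W_{|\lambda|+2}\HH^2(\M_2,\V_\lambda)=0$ unless $\lambda=(a,a)$ with $a$ even. This group is a quotient of the corresponding group for $\A_2$, which is given by \cite[Theorem 2.1]{P2}.
\end{enumerate}

\subsection{Ghosts}
Let $Z\subset\Mbar_{2,n}$ be a union of boundary divisors. A \emph{$Z$-ghost} is a homology class on $Z$ which comes from the normalization of $Z$ and vanishes on $\Mbar_{2,n}$. The $Z$-ghosts of complex codimension $r$ are identified with $\gr^W_{2r}\HH^{2r-1}(\Mbar_{2,n}\smallsetminus Z)$ by the connecting map \cite[Proposition 4.2]{Q}.

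Let $\Gh^r_n$ be this space for $Z=\Delta_0$, the complement of $\M_{2,n}^\ct$. By \cite[Propositions 4.5, 4.7, and 4.9]{Q}, only one graded piece of the Leray filtration contributes:
\begin{equation}\label{ghosts}
\Gh^r_n\cong\bigoplus_a\EE_a\otimes\Hom_{\Sp_4}\big(V_{a,a},\HH^{2r-4}(C[n])\big)\,,\qquad\EE_a=\gr^W_{2a+4}\HH^3(\A_2,\V_{a,a})\,.
\end{equation}
Tautological operators act through the second tensor factors. The dimension of $\EE_a$ is the number of normalized cuspidal eigenforms of weight $2a+4$ with $L(f,\frac12)=0$. By Theorem \ref{central},
\begin{equation}\label{even}
\EE_a=0\quad\text{for $a$ even.}
\end{equation}
For odd $a$, the cusp forms of weight $2a+4$ are the multiples of the weight $18$ cusp form by modular forms of weight $2(a-7)$. Hence $\dim\EE_a=\dim\T_{a-7}$ for odd $a$.

The space $\Hom_{\Sp_4}(V_{a,a},\HH^{2a}(C[2a]))$ is the irreducible representation of $\Sigma_{2a}$ of type $(2^a)$ \cite[Proposition 4.10]{Q}. Its vectors which are antisymmetric in both colors form a line. We choose a generator $e_a$ of this line.

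\subsection{Proof of Theorem \ref{which}}
By Corollary \ref{primary}, we may assume that $P\in\T_m$ is nonzero. Let $n=2k$. By Lemma \ref{lower}, all the operators of Lemma \ref{fiber}(ii) kill $\QQ_P$.

Suppose $m$ is even, so $k$ is odd. We must show that integration over $\QQ_P$ is zero on $\HH^{n+2}(\Mbar_{2,n})$. It is zero on tautological classes by \cite[Theorem 2.5]{Q}. These include the classes pushed forward from $\Mbar_{1,n+2}$, whose even cohomology is tautological \cite{P1}. It is also zero on classes pushed forward from the divisors with two genus $1$ components, because these divisors are disjoint from the strata in $\QQ_P$. By \cite[Corollaire 8.2.8]{Deligne}, integration over $\QQ_P$ factors through $W_{n+2}\HH^{n+2}(\M^\rt_{2,n})$.

By (L1), the latter space is spanned by tautological classes and the subspace
\[
W_{n+2}\HH^2(\M_2,\mathcal R^n)=\bigoplus_\lambda W_{|\lambda|+2}\HH^2(\M_2,\V_\lambda)\otimes\Hom_{\Sp_4}\big(V_\lambda,\HH^n(C[n])\big)\,.
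\]
Since $k$ is odd, (L3) shows that no $\lambda$ with $|\lambda|=n$ contributes. By Lemma \ref{fiber}(ii), the subspace is spanned by images of pure classes under the adjoints of operators which kill $\QQ_P$. Pure classes extend to the compactifications, so the projection formula shows $\QQ_P\in\Coh$.

Conversely, suppose $\QQ_P\in\Coh$. Its class $(\QQ_P)_{\Delta_0}\in\HH_*(\Delta_0)$ is then a ghost, and it is nonzero by \cite[Proposition 3.2]{Q}. By Lemma \ref{fiber}(ii), it lies in the summand $a=k$ of \eqref{ghosts}. So $k$ is odd by \eqref{even}. \qed

\begin{prop}\label{generate}
For even $m$, the map $P\mapsto(\QQ_P)_{\Delta_0}$ is an isomorphism $\T_m\to\EE_k\otimes e_k$. The images of these classes under tautological operators span all $\Gh^r_n$. Conversely, every nonzero element of $\Gh_n^r$ is sent by some tautological operator to a nonzero class of this form.
\end{prop}

\begin{proof}
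We have just seen that the map is injective with image in $\EE_k\otimes e_k$, and the dimensions agree. The other claims follow from \eqref{ghosts}, \eqref{even}, Lemma \ref{fiber}(i), and the semisimplicity of representations of $\Sp_4$.
\end{proof}

\section{Comparison with the \texorpdfstring{$3$}{3}-spin relations}\label{sec:spin}

\subsection{From ghosts to relations}
Let $\Str^{\mathrm{irr}}_{g,n}\subset\Str^*_{g,n}$ be the span of the graphs with a nonseparating edge. Each element of $\Str^{\mathrm{irr}}_{2,n}$ has a class in $\HH_*(\Delta_0)$, compatibly with tautological operators. Every ghost is such a class, since the even cohomology of $\Mbar_{1,n+2}$ is tautological.

We will use Deligne's descent sequence \cite[Proposition 8.2.5]{Deligne}. Let $Y_0\to Y$ and $Y_1\to Y_0\times_YY_0$ be surjections of proper varieties (or Deligne--Mumford stacks), with $Y_0,Y_1$ nonsingular. Then
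\begin{equation}\label{descent}
\HH_*(Y_1)\xrightarrow{\ q_{1*}-q_{2*}\ }\HH_*(Y_0)\longrightarrow\HH_*(Y)
\end{equation}
is exact, where $q_1,q_2$ are the projections.

\begin{lem}\label{irr}
If $\alpha\in\Str^{\mathrm{irr}}_{2,n}$ has class zero in $\HH_*(\Delta_0)$, then $\alpha\in\Spin$.
\end{lem}

\begin{proof}
Write $\alpha=\xi_*\beta$ for the gluing map $\xi:\Mbar_{1,n+2}\to\Delta_0$. By \cite[Appendix A]{GP}, we may take $Y_1$ in \eqref{descent} to be a disjoint union of products of moduli spaces of genus at most $1$, each with at most one factor of genus $1$. Its even homology is tautological. So there is a formal class $\eta$ with $\beta-q_{1*}\eta+q_{2*}\eta\in\Coh^*_{1,n+2}=\Spin^*_{1,n+2}$. Now apply $\xi_*$, and note that $\xi_*q_{1*}=\xi_*q_{2*}$ on strata algebras.
\end{proof}

We obtain maps
\[
\Phi:\Gh^r_n\longrightarrow\Coh^r_{2,n}/\Spin^r_{2,n}
\]
which commute with tautological operators. We will show that they are bijective.

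\subsection{Injectivity}
Let $\Delta$ be the full boundary of $\Mbar_{2,n}$. The next result is proven for $a=7$ in \cite[Proposition 4.4]{Q}, by an argument which needs $2a<20$. We follow that argument, with a new treatment of the second differential.

\begin{prop}\label{survive}
Let $a$ be odd and $n=2a$. The map $\HH_*(\Delta_0)\to\HH_*(\Delta)$ is injective on the summand of $\Gh^{a+2}_n$ indexed by $a$ in \eqref{ghosts}.
\end{prop}

\begin{proof}
Let $h:\mathcal C^n\to\M_2$ be the fiber power of the universal curve. The map on ghosts is dual to the weight $n+2$ part of
\[
\HH_c^{n+3}(\M_{2,n})\longrightarrow\HH_c^{n+3}(\mathcal C^n)\longrightarrow\HH_c^{n+3}(\M_{2,n}^\ct)\,.
\]
The map $\gr^W_{n+2}\HH^3_c(\M_2,\V_{a,a})\to\gr^W_{n+2}\HH^3_c(\A_2,\V_{a,a})$ is surjective by \cite[Proposition 4.7]{Q}, and all copies of $\V_{a,a}$ in $\mathcal R^n$ come from $R^nh_*\Q$. So it is enough to show that $\gr^W_{n+2}\HH^3_c(\M_2,\V)$ lies in the image of the first arrow, for every summand $\V\cong\V_{a,a}$ of $R^nh_*\Q$.

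The extension by zero of $\Q$ from $\M_{2,n}$ to $\mathcal C^n$ has a resolution $\mathcal L^\bullet$, where $\mathcal L^p$ is a sum of constant sheaves on diagonals of codimension $p$. With $K^p=Rh_*\mathcal L^p$, we get the spectral sequence
\[
E_1^{pq}=\HH_c^q(\M_2,K^p)\implies\HH_c^{p+q}(\M_{2,n})
\]
of \cite[Section 4.3.3]{Q}. We must show that all differentials vanish on the weight $n+2$ part of $\HH_c^3(\M_2,\V)\subset E_1^{0,n+3}$. For $d_3,d_4,\dots$, the targets have smaller weights.

By \cite[Proposition 4.13]{Q}, which comes from \cite{PTY}, algebraic correspondences split each $K^p$ into its shifted cohomology sheaves, compatibly with the maps $K^p\to K^{p+1}$. Since $V_{a,a}$ does not occur in $\HH^*(C^{n-1})$, the composite $\V[-n]\to K^0\to K^1$ is zero. So $d_1$ vanishes, and $\V[-n]\to K^0$ lifts to $Rh_*[\mathcal L^0\to\mathcal L^1]$. Composing with the connecting morphism gives
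\[
o:\V[-n]\longrightarrow K^2[-1]\,,
\]
which induces $d_2$. By (L1), the row $E_1^{\bullet,n+2}$ is the direct sum of the complexes
\[
\HH^4_c(\M_2,\mathcal H^{n-2}K^\bullet)\qquad\text{and}\qquad\HH^6_c(\M_2,\mathcal H^{n-4}K^\bullet)\,.
\]

The second complex is exact at $\bullet=2$. Indeed, the cohomology of the complex of semisimple local systems $\mathcal H^{n-4}K^\bullet$ at this place has fiber $\gr^W_{n-4}\HH_c^{n-2}$ of the configuration space of $n$ points on $C$. This group vanishes, as the configuration space has cohomological dimension $n+1$.

By (L3) and Poincar\'e duality, only summands $\V_{b,b}$ with $b$ even contribute to the weight $n+2$ part of the first complex. The corresponding components of $o$ lie in $\HH^1(\M_2,\V_{a,a}\otimes\V_{b,b})$. Now $V_{a,a}$ is the space of harmonic polynomials of degree $a$ for $\mathrm{SO}_5$. All $\mathrm{SO}_5$-invariants of three vectors have even degree, so $V_{a,a}\otimes V_{b,b}$ does not contain $V_{2,2}$ when $a+b$ is odd. By (L2), these components of $o$ vanish. Hence $d_2$ vanishes in weight $n+2$.
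\end{proof}

\begin{prop}\label{inj}
The maps $\Phi$ are injective.
\end{prop}

\begin{proof}
Otherwise, Proposition \ref{generate} gives a nonzero $P\in\T_m$, with $m$ even, such that $\QQ_P\in\Spin$. We argue as in \cite[Section 5]{Q}. The space $\Spin^{k+2}_{2,2k}$ is spanned by pushforwards of relations from boundary strata and by interior relations. An interior relation depends $\Sigma_{2k}$-equivariantly on integers $a_1,\dots,a_{2k}\ge0$ with $\sum a_i\le3k+3$. Its antisymmetrization is zero unless the $a_i$ of each color are distinct. This would force $\sum a_i\ge k(k-1)$, which is impossible for $k\ge7$. So $\QQ_P$ is a sum of pushforwards of relations, and has class zero in $\HH_*(\Delta)$. This contradicts Proposition \ref{survive}.
\end{proof}

\subsection{Surjectivity}
Let $B=\Mbar_{2,n}\smallsetminus\M_{2,n}^\rt$, and let $\Str^B_{2,n}$ be the span of the graphs without a genus $2$ vertex. We use two earlier results.
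\begin{enumerate}[(R1)]
\item By Tavakol \cite{Tavakol}, combined with \cite[Section 4]{PT}, the relations in the tautological cohomology of $\M^\rt_{2,n}$ are generated by relations at genus $0$ vertices, relations with at most $3$ markings, and one $\Sigma_6$-invariant relation with $6$ markings. The last expresses $\bigwedge^6\HH^1(C)=0$.
\item By a computation of Bergstr\"om and Wennink \cite[Proposition 5.2]{BW}, we have $\Coh^*_{2,n}=\Spin^*_{2,n}$ for $n\le4$, and the same holds for the $(\Sigma_2)^3$-invariant parts when $n=6$.
\end{enumerate}

Let $\mathcal P=\A_2\smallsetminus\M_2$ be the locus of products of elliptic curves, and let $F$ be the fiber of $\M_{2,n}^\ct$ over a point of $\mathcal P$. Let $O$ be a small ball around this point in an orbifold chart. Over $O$, the divisor $B$ is homeomorphic to $F\times(O\cap\mathcal P)$, so we have a restriction map $\HH_*(B)\to\HH_{*-4}(F)$.

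\begin{lem}\label{sep}
If $\alpha\in\Str^B_{2,n}$ restricts to zero in $\HH_*(F)$, then $\alpha\in\Spin^*_{2,n}+\Str_{2,n}^{\mathrm{irr}}$.
\end{lem}

\begin{proof}
Modulo $\Str^{\mathrm{irr}}_{2,n}$, we have $\alpha=\xi_*\beta$, where $\xi:Y_0\to\Mbar_{2,n}$ is the disjoint union of the gluing maps for one-edge graphs with two genus $1$ vertices. As in Lemma \ref{irr}, the fiber product $Y_1$ of $Y_0$ with itself is a union of products of moduli spaces of genus at most $1$. Both $Y_0$ and $Y_1$ are smooth and proper over $\mathcal P$.

The ring $\Str^*_{1,l}/(\Spin^*_{1,l}+\Str^{\mathrm{irr}}_{1,l})$ is the tautological cohomology of $\M^\ct_{1,l}$. By \cite[Proposition 3.1]{P3}, it maps isomorphically onto the monodromy invariants in the cohomology of a fiber over $\M_{1,1}$. The same therefore holds for $Y_0$ and $Y_1$ over $\mathcal P$.

Apply \eqref{descent} to the fibers of $Y_1$ and $Y_0$, which cover $F$. Monodromy acts semisimply on the first two terms. Hence the restriction of $\beta$ is the image of an invariant class, represented by a formal class $\eta$ on $Y_1$. Then $\beta-q_{1*}\eta+q_{2*}\eta$ is a sum of $3$-spin relations and graphs with a nonseparating edge. Applying $\xi_*$ proves the lemma.
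\end{proof}

\begin{prop}\label{surj}
The maps $\Phi$ are surjective.
\end{prop}

\begin{proof}
For $n\le6$, the normalization of $B$ has only tautological cohomology. So the generators in (R1) extend to elements of $\Coh$, which we may take to be $\Sigma_6$-invariant when $n=6$. They lie in $\Spin$ by (R2). Hence, modulo $\Spin$, any $\rho\in\Coh^r_{2,n}$ can be assumed to lie in $\Str^B_{2,n}$.

The class of $\rho$ in $\HH_*(B)$ is a $B$-ghost, so it is the boundary of a class $u\in W_{2r}\HH^{2r-1}(\M^\rt_{2,n})$. By (L1), there is an exact sequence
\[
0\to\HH^3(\M_2,\mathcal R^{2r-4})\to\HH^{2r-1}(\M_{2,n}^\rt)\to\HH^1(\M_2,\mathcal R^{2r-2})\to0\,.
\]
By (L2), the last term is $\HH^1(\M_2,\V_{2,2})\otimes\Hom_{\Sp_4}(V_{2,2},\HH^{2r-2}(C[n]))$, and is pure of weight $2r$. By Lemma \ref{fiber}(i), it is spanned by the images under tautological operators of the same term for $(n,r)=(4,3)$. For $n=4$, every $B$-ghost is the class of an element of $\Str^B_{2,4}\cap\Coh$, which lies in $\Spin$ by (R2). After changing $\rho$ by an element of $\Str^B_{2,n}\cap\Spin$, we may thus assume $u\in\HH^3(\M_2,\mathcal R^{2r-4})$.

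Since $O\smallsetminus\mathcal P$ is homotopy equivalent to a circle, $u$ vanishes over it. So $\rho$ restricts to zero in $\HH_*(F)$. By Lemma \ref{sep}, $\rho$ is congruent modulo $\Spin$ to an element of $\Str^{\mathrm{irr}}_{2,n}\cap\Coh$.
\end{proof}

\subsection{Proofs of Theorems \ref{notspin} and \ref{complete}}
If $\QQ_P\in\Spin$, then $(\QQ_P)_{\Delta_0}$ is a ghost in the kernel of $\Phi$. It is zero by Proposition \ref{inj}, so $P=0$ by \cite[Proposition 3.2]{Q}. This proves Theorem \ref{notspin}.

Theorem \ref{complete} follows from the bijectivity of $\Phi$, the decomposition \eqref{ghosts}, and Proposition \ref{generate}. The generators correspond to a basis of $\bigoplus_a\EE_a$. None is redundant, because tautological operators act only on the second factors in \eqref{ghosts}. \qed

\section{Proof of Theorem \ref{central}}\label{sec:central}

\subsection{A Banach representation}
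Let $f=\sum a_nq^n$ be a normalized cuspidal eigenform of level one and weight $2h+2$, with $h$ odd. Embed its coefficients in a sufficiently large finite extension $E$ of $\Q_3$, with ring of integers $\OO$, uniformizer $\varpi$, and residue field $\F$. Let
\[
G=\PGL_2(\Q_3)\,,\qquad K=\PGL_2(\Z_3)\,,\qquad K_1=\ker\big(K\to\PGL_2(\F_3)\big)\,,
\]
and consider the elements
\[
t=\diag(3,1)\,,\qquad\varepsilon=\diag(-1,1)\,,\qquad\gamma=\diag(4,1)\,,\qquad s=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Let $T\cong1+3\Z_3$ be the closed subgroup generated by $\gamma$. The character $\omega:G\to\F_3^\times$ is the reduction of the unit part of the determinant. The Steinberg representations of $G$ and of $\PGL_2(\F_3)$ are
\[
\St=C^\infty(\PP^1(\Q_3),\F)/\F\,,\qquad\st=\ker\big(\deg:\F[\PP^1(\F_3)]\to\F\big)\,.
\]
The irreducible smooth representations of $K$ over $\F$ are $\mathbf1$, $\omega$, $\st$, and $\st\otimes\omega$. All are self-dual, and $\st\subset\St$. The Frattini quotient of $K_1$ is the adjoint representation, which is $\st\otimes\omega$.

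Let $V=\Sym^{2h}(EX\oplus EY)\otimes\det^{-h}$, and let $V_\OO$ be the lattice of integral polynomials. Let $x_0$ be the vertex of the Bruhat--Tits tree fixed by $K$. The group $G$ acts on $V$-valued functions $\phi$ on the vertices by $(g\phi)(x)=g\phi(g^{-1}x)$. We call $\phi$ \emph{integral} if $\phi(gx_0)\in gV_\OO$ for all $g$, and \emph{bounded} if a nonzero multiple is integral. Let $\mathcal B$ be the space of bounded functions satisfying
\begin{equation}\label{hecke}
\sum_{y\text{ adjacent to }x}\phi(y)=3^{-h}a_3\,\phi(x)\,.
\end{equation}

\begin{prop}[Berger--Breuil, Berger]\label{BB}
The space $\mathcal B$ is the continuous dual of a topologically irreducible admissible unitary Banach representation of $G$. The reduction of this representation modulo $\varpi$ has length $4$, with constituents $\mathbf1$, $\St$, $\omega$, and $\St\otimes\omega$.
\end{prop}

\begin{proof}
By Hatada \cite{Hatada}, we have $a_3\equiv0$ and $a_\ell\equiv1+\ell$ modulo $\varpi$ for primes $\ell\ne3$. Moreover, $a_3\equiv4\pmod8$ as algebraic integers, so $a_3^2\ne4\cdot3^{2h+1}$. By \cite{Scholl}, the $3$-adic representation of $f$ restricts at $3$ to the irreducible crystalline representation with parameters $(2h+2,a_3)$. Its Frobenius eigenvalues are distinct, and its semisimplified reduction is the sum of the trivial and cyclotomic characters.

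The Banach representation attached to these parameters is the completion of the cokernel of the Hecke operator minus $a_3$ on the compact induction of $\Sym^{2h}$. After twisting to make the central character trivial, its dual is $\mathcal B$. It is irreducible and admissible by \cite[Section 5.3]{BB}. By \cite[Th\'eor\`eme A]{Berger}, its semisimplified reduction is given by Breuil's mod $p$ correspondence. For the above Galois representation and $p=3$, this is the semisimplification of $C^\infty(\PP^1(\Q_3),\F)\otimes(\mathbf1\oplus\omega)$.
\end{proof}

A \emph{lattice} will mean a nonzero $G$-stable finitely generated $\OO[[K]]$-submodule of $\mathcal B$. We use the duality of \cite{ST}. By admissibility and the noetherianity of $\OO[[K]]$, the $G$-orbit of any nonzero element spans a lattice. By irreducibility, all lattices are commensurable. Hence, for every lattice $N$, the module $N/\varpi N$ is the linear dual of a smooth representation with the four constituents above.

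\subsection{The modular symbol}
We recall two facts from \cite{Manin}. First, there is a nonzero $\PGL_2(\Z)$-equivariant homomorphism
\[
\varphi:\mathrm{Div}^0(\PP^1(\Q))\longrightarrow V_\OO
\]
with the Hecke eigenvalues of $f$. The coefficient of $(XY)^h$ in $\varphi([\infty]-[0])$ vanishes if and only if $L(f,\frac12)=0$. Second, $[\infty]-[0]$ generates $\mathrm{Div}^0(\PP^1(\Q))$ over $\Z[\PGL_2(\Z)]$.

For a divisor $D$ of degree zero, define
\[
\phi_D(gx_0)=g\,\varphi(g^{-1}D)\,,\qquad g\in\PGL_2(\Z[\tfrac13])\,.
\]
The function $\phi_D$ is integral, and \eqref{hecke} is the eigenvalue equation for the Hecke operator at $3$. The map $D\mapsto\phi_D$ is $\PGL_2(\Z[\frac13])$-equivariant. So $z=\phi_{[\infty]-[0]}$ is a nonzero element of $\mathcal B$ with
\begin{equation}\label{manin}
tz=z\,,\qquad\varepsilon z=z\,,\qquad sz=-z\,,\qquad(1+\tau+\tau^2)z=0\,,
\end{equation}
where $\tau\in\mathrm{PSL}_2(\Z)$ permutes $0,\infty,1$ cyclically.

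\begin{lem}\label{gen}
The module $N=\OO[[K]]z$ is a lattice. Every irreducible $K$-quotient of $N/\varpi N$ is isomorphic to $\st$.
\end{lem}

\begin{proof}
Since $\Z_3^\times$ is generated by $-1$ and the squares, $\PGL_2(\Z)$ is dense in $K$. So $N$ is the weak closure of the $\OO$-span of all $\phi_D$. It is stable under $K$ and $\PGL_2(\Z[\frac13])$, and hence under $G$.

The image of $z$ in an irreducible quotient is nonzero and satisfies the last three equations of \eqref{manin}. The two characters take equal values on $\varepsilon$ and $s$, so they are excluded. In $\st\otimes\omega$, the equations for $\varepsilon$ and $s$ force the image to be a multiple of $[1]-[-1]$. But
\[
(1+\tau+\tau^2)([1]-[-1])=[0]+[1]+[\infty]\ne0\,.\qedhere
\]
\end{proof}

\begin{lem}\label{divide}
If $L(f,\frac12)=0$, then $z=(\gamma-\gamma^{-1})z'$ for some $z'\in\mathcal B$ fixed by $\varepsilon$ and $s$.
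\end{lem}

\begin{proof}
For $n\ge0$, let $x_n$ be the vertex given by $\Z_3(X+Y)+\Z_3\,3^nX$, and let $O_n=Tx_n$. The vertex $x_n$ is fixed by $s$. Every $T$-orbit of vertices is a translate of some $O_n$ under $\langle t,\varepsilon\rangle$. For such an orbit $O$, let $c_O(\phi)$ be the coefficient of $(XY)^h$ in $\sum_{x\in O}\phi(x)$.

On the functions supported on $O$, the element $\gamma$ is semisimple. Its eigenvalues are $4^j\zeta$, with $|j|\le h$ and $\zeta$ a root of unity of $3$-power order. The eigenvalue $1$ is simple and $c_O$ is invariant. So $\gamma-\gamma^{-1}$ has image $\ker c_O$ and is bijective there. Thus the space of all functions killed by every $c_O$ is the image of $\gamma-\gamma^{-1}$. It is stable under $t$, $\varepsilon$, $s$, and summation over adjacent vertices.

By hypothesis, $c_{O_0}(z)=0$. Summing \eqref{hecke} over $O_n$ and using $tz=\varepsilon z=z$, we find by induction on $n$ that $c_O(z)=0$ for every orbit $O$. There is therefore a unique function $z'$ with
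\[
(\gamma-\gamma^{-1})z'=z\qquad\text{and}\qquad c_O(z')=0\ \text{ for all }O\,.
\]
By uniqueness, $z'$ satisfies \eqref{hecke} and is fixed by $t$ and $\varepsilon$. It is fixed by $s$ as well, because $s$ anticommutes with $\gamma-\gamma^{-1}$ and $sz=-z$.

It remains to bound $z'$ on $O_n$, uniformly for $n\ge1$. Let $\delta_n$ be the integral function supported at $x_n$ with value $3^{-nh}(X+Y)^{2h}$. The element $\diag(1+3^ni,1)\in T$ fixes $x_n$, and takes this value to a unit multiple of
\[
3^{-nh}\big((X+Y)+i\cdot3^nX\big)^{2h}\,.
\]
For $0\le i\le2h$, these vectors span a submodule of the integral values at $x_n$ whose index is finite and independent of $n$, by the Vandermonde determinant. So there is a nonzero $\mu\in\OO$, independent of $n$, with
\[
\mu z|_{O_n}=\theta_n\delta_n\,,\qquad\theta_n\in\OO[[T]]\,.
\]

Since $h$ is odd, $s\delta_n=-\delta_n$. Since also $sz=-z$, we may replace $\theta_n$ by its average under the involution $\gamma\mapsto\gamma^{-1}$. As $c_{O_n}(\delta_n)\ne0$, the element $\theta_n$ lies in the augmentation ideal $J=(\gamma-\gamma^{-1})$. The involution acts by $-1$ on $J/J^2$, so $\theta_n\in J^2$. Write $\theta_n=(\gamma-\gamma^{-1})\theta_n'$ with $\theta_n'\in J$. Then $c_{O_n}(\theta'_n\delta_n)=0$, and hence $\mu z'|_{O_n}=\theta_n'\delta_n$ is integral.
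\end{proof}

\subsection{Representation theory modulo \texorpdfstring{$3$}{3}}

\begin{lem}\label{modp}
Let $\pi$ be a smooth representation of $G$ of finite length, with constituents among $\mathbf1$, $\St$, $\omega$, $\St\otimes\omega$, each occurring at most once. Let $\ell:\pi\to\F$ be a functional which is invariant under $T$, $\varepsilon$, and $s$, and is nonzero on every nonzero subrepresentation. Then neither $\omega$ nor $\St\otimes\omega$ occurs in $\pi$.
\end{lem}

\begin{proof}
Let $I\subset K$ be the upper triangular Iwahori subgroup, so $I=I_1\rtimes\langle\varepsilon\rangle$ with $I_1$ pro-$3$. The element $\Pi=\left(\begin{smallmatrix}0&1\\3&0\end{smallmatrix}\right)$ normalizes $I_1$ and commutes with $\varepsilon$ in $G$. The line $\St^{I_1}$ is spanned by the characteristic function $e$ of $\Z_3$. The description of measures on $\PP^1(\Q_3)$ by harmonic cochains gives the standard presentation of $\St$, with generator $e$ and relations
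\begin{equation}\label{present}
Ie=e\,,\qquad\Pi e=-e\,,\qquad\sum_{g\in K/I}ge=0\,.
\end{equation}

\vspace{5pt}
\noindent\emph{Step 1: the socle.} The group $\Z_3$ has no nonzero invariant measure with values in $\F$. So a $T$-invariant functional on $\St$ is a multiple of the difference of the evaluations at $0$ and $\infty$. This difference is fixed by $\varepsilon$ and negated by $s$. Since $\omega(\varepsilon)=-1$, none of $\St$, $\omega$, $\St\otimes\omega$ has a nonzero functional invariant under $T$, $\varepsilon$, and $s$. Assuming $\pi\ne0$, its socle is thus $\mathbf1=\F\cdot1$, and $\ell(1)\ne0$.

Let $A\subset\pi$ be the largest subrepresentation with constituents among $\mathbf1$ and $\St$. We claim that $A$ is $\mathbf1$ or $C^\infty(\PP^1(\Q_3),\F)$. In an extension of $\St$ by $\mathbf1$, the vector $e$ has a lift satisfying the first two relations of \eqref{present}, because $\Hom(I,\F)=0$. The extension is determined by the scalar on the right side of the third relation. So there is only one nonsplit extension up to isomorphism, and the claim follows.

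\vspace{5pt}
\noindent\emph{Step 2: a canonical lift.} Suppose $A\ne\pi$, and choose an irreducible $\sigma\subset\pi/A$. Then $\sigma$ is $\omega$ or $\St\otimes\omega$. The line $\sigma^{I_1}=\F e'$ is negated by $\varepsilon$ and preserved by $\Pi$.

The map $\HH^1(I_1,\F)\to\HH^1(I_1,A)$ is onto the $(-1)$-eigenspace of $\varepsilon$. To see this for $A\ne\mathbf1$, note that $I_1$ has two orbits on $\PP^1(\Q_3)$, whose stabilizers are its upper and lower triangular subgroups. By Shapiro's lemma, the eigenspace is spanned by one homomorphism on each stabilizer. These are the restrictions of the homomorphisms
\[
I_1\to\F_3\,,\qquad\begin{pmatrix}a&b\\3c&1\end{pmatrix}\mapsto b\quad\text{and}\quad\begin{pmatrix}a&b\\3c&1\end{pmatrix}\mapsto c\,,
\]
each of which vanishes on the other stabilizer.

Consequently, $e'$ has a lift $\tilde e\in\pi$ with
\[
\varepsilon\tilde e=-\tilde e\,,\qquad(g-1)\tilde e=\chi(g)\cdot1\quad\text{for }g\in I_1\,,
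\]
where $\chi:I_1\to\F$ is a homomorphism. Such a lift is unique, since $\varepsilon$ acts trivially on $\mathbf1$ and on $\St^{I_1}$. Hence $\tilde e$ is an eigenvector for $\Pi$.

\vspace{5pt}
\noindent\emph{Step 3: splitting.} For $g\in K$, we have $(\gamma-1)g\tilde e=\chi(g^{-1}\gamma g)\cdot1$. Applying $\ell$ gives $\chi(g^{-1}\gamma g)=0$. The conjugates of $\gamma$ generate $K_1$ topologically, as its Frattini quotient is irreducible. So $\tilde e$ is fixed by $K_1$, and then also by $\Pi K_1\Pi^{-1}$. These two groups generate $I_1$.

The $K$-span of $\tilde e$ is therefore a quotient of $\mathrm{Ind}_I^K\omega=\omega\oplus(\st\otimes\omega)$. Each summand has an $I_1$-fixed vector negated by $\varepsilon$, while $A$ has none. So the $K$-span of $\tilde e$ maps isomorphically onto that of $e'$. If $\sigma=\omega$, the line $\F\tilde e$ is stable under $K$ and $\Pi$, which generate $G$. If $\sigma=\St\otimes\omega$, then $\tilde e$ satisfies the twisted relations \eqref{present}. In both cases $\sigma$ embeds in $\pi$, which contradicts Step 1.
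\end{proof}

\subsection{End of the proof}
Suppose $L(f,\frac12)=0$, and let $z'$ be as in Lemma \ref{divide}. Let $N'$ be the lattice spanned by $Gz'$. It contains $N=\OO[[K]]z$. Let $\overline N$ be the image of $N$ in $N'/\varpi N'$. By Lemma \ref{gen}, we have an exact sequence of $G$-modules
\[
0\longrightarrow\overline N\longrightarrow N'/\varpi N'\longrightarrow M\longrightarrow0\,.
\]
Let $\pi_{\overline N}$ and $\pi_M$ be the smooth representations dual to the outer terms. Together, they contain each of $\mathbf1$, $\St$, $\omega$, $\St\otimes\omega$ exactly once.

The image of $z'$ generates $M$ topologically under $G$. It is fixed by $\varepsilon$, $s$, and $\gamma^2$, hence also by $T$. By Lemma \ref{modp}, the constituents of $\pi_M$ are among $\mathbf1$ and $\St$. In particular, $\overline N\ne0$.

By Lemma \ref{gen}, every irreducible $K$-subrepresentation of $\pi_{\overline N}$ is $\st$. An irreducible $G$-subrepresentation of $\pi_{\overline N}$ must then be $\St$, since the other three candidates contain $\mathbf1$, $\omega$, and $\st\otimes\omega$ respectively. So $\St$ does not occur in $\pi_M$, and $G$ acts trivially on $M$.

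Hence $g\mapsto(g-1)z'$ defines a continuous cocycle with values in $\overline N$. Compose it with a $K$-equivariant surjection $\overline N\to\st$ to obtain a cocycle $c:K\to\st$. The restriction of $c$ to $K_1$ is a $K$-equivariant homomorphism $K_1\to\st$. It is zero, because the Frattini quotient of $K_1$ is $\st\otimes\omega$. The image of $z$ in $\st$ is therefore
\[
c(\gamma)-c(\gamma^{-1})=0\,.
\]
This is impossible, since $z$ generates $N$ over $\OO[[K]]$. \qed

\section{Do the new relations hold in Chow?}\label{sec:chow}

We do not answer this question. Our results do reduce Pixton's conjecture in genus $2$ to an explicit list of cycles.

\begin{cor}
The equality $\Spin^*_{2,n}=\Chow^*_{2,n}$ holds for $n\le13$. It holds for all $n$ if and only if $\QQ_P$ is nonzero in Chow for every nonzero homogeneous $P\in\Q[p_2,p_3^2]$.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{complete}, and the necessity of the condition from Theorem \ref{notspin}. Conversely, suppose there is a Chow relation outside $\Spin$. It is the image under $\Phi$ of a nonzero ghost. By Proposition \ref{generate}, a tautological operator sends it to $\QQ_P$ modulo $\Spin$, for some nonzero $P\in\T_m$ with $m$ even. Then $\QQ_P$ vanishes in Chow.
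\end{proof}

For $P=1$, the non-vanishing follows from a conjecture of Harder by \cite[Theorem 1.6]{Q}.

\begin{thebibliography}{99}
\small

\bibitem{Berger} L. Berger, \emph{Repr\'esentations modulaires de $\mathrm{GL}_2(\Q_p)$ et repr\'esentations galoisiennes de dimension $2$}, Ast\'erisque 330 (2010).

\bibitem{BB} L. Berger and C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\mathrm{GL}_2(\Q_p)$}, Ast\'erisque 330 (2010).

\bibitem{BW} J. Bergstr\"om and T. Wennink, \emph{Deligne's weight spectral sequence and tautological cohomology of the moduli space of curves}, arXiv:2603.26962.

\bibitem{Q} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton, and J. Schmitt, \emph{A new tautological relation on $\Mbar_{2,14}$ in cohomology}, arXiv:2611.17536.

\bibitem{CW} P. Colmez and S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, preprint (2021).

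\bibitem{CF} J. B. Conrey and D. Farmer, \emph{Hecke operators and the nonvanishing of $L$-functions}, in Topics in Number Theory, Kluwer (1999).

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{Emerton} M. Emerton, \emph{$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups}, Duke Math. J. 130 (2005).

\bibitem{FM} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).

\bibitem{GM} A. Ghitza and A. McAndrew, \emph{Experimental evidence for Maeda's conjecture on modular forms}, Tbilisi Math. J. 5 (2012).

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003).

\bibitem{Hatada} K. Hatada, \emph{Eigenvalues of Hecke operators on $\mathrm{SL}(2,\Z)$}, Math. Ann. 239 (1979).

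\bibitem{Janda} F. Janda, \emph{Relations on $\Mbar_{g,n}$ via equivariant Gromov--Witten theory of $\PP^1$}, Algebr. Geom. 4 (2017).

\bibitem{Keel} S. Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).

\bibitem{Luo} W. Luo, \emph{Nonvanishing of the central $L$-values with large weight}, Adv. Math. 285 (2015).

\bibitem{Manin} Yu. Manin, \emph{Periods of parabolic forms and $p$-adic Hecke series}, Math. USSR-Sb. 21 (1973).

\bibitem{OpenAI} OpenAI, \emph{A high-arity counterexample to Pixton completeness in Chow}, preprint (2026), github.com/openai/math.

\bibitem{PPZ} R. Pandharipande, A. Pixton, and D. Zvonkine, \emph{Relations on $\Mbar_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem{P1} D. Petersen, \emph{The structure of the tautological ring in genus one}, Duke Math. J. 163 (2014).

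\bibitem{P2} D. Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).

\bibitem{P3} D. Petersen, \emph{Tautological rings of spaces of pointed genus two curves of compact type}, Compos. Math. 152 (2016).

\bibitem{PTY} D. Petersen, M. Tavakol, and Q. Yin, \emph{Tautological classes with twisted coefficients}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{PT} D. Petersen and O. Tommasi, \emph{The Gorenstein conjecture fails for the tautological ring of $\Mbar_{2,n}$}, Invent. Math. 196 (2014).

\bibitem{Pixton} A. Pixton, \emph{Conjectural relations in the tautological ring of $\Mbar_{g,n}$}, arXiv:1207.1918.

\bibitem{ST} P. Schneider and J. Teitelbaum, \emph{Banach space representations and Iwasawa theory}, Israel J. Math. 127 (2002).

\bibitem{Scholl} A. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

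\bibitem{Tavakol} M. Tavakol, \emph{The tautological ring of the moduli space $M_{2,n}^{rt}$}, Int. Math. Res. Not. (2014).

\bibitem{Watanabe} T. Watanabe, \emph{On the completion of the mapping class group of genus two}, arXiv:1609.05552.

\bibitem{QQ} \emph{A candidate for a new tautological relation on $\Mbar_{4,27}$ in Chow}, arXiv:2612.25496.

\end{thebibliography}

\end{document}
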